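\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{eg}{Example}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cU{\mathcal U}
\newcommand\fg{\mathfrak g}
\newcommand\la{\lambda}
\newcommand\ep{\varepsilon}
\newcommand\ps[1]{[\![#1]\!]}
\newcommand\lau[1]{(\!(#1)\!)}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Mat{Mat}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\coker{coker}

\title{Core multipartitions and finite modules\\ over plane curve singularities}
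\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R$ be a reduced plane curve singularity over a finite field. The \emph{volume} of $R$ is the sum of $1/|\Aut Q|$ over the isomorphism classes of finite $R$-modules $Q$. Huang, Jiang and Oblomkov conjectured that this is always an infinite product of Rogers--Ramanujan type, and Huang, Lau and Ono proved it for $y^a=x^b$ with $a,b$ coprime. We prove it for every $R$, with an explicit product. Each step in the resolution of $R$ contributes an alternating sum over core multipartitions. We also answer a question of Huang, by showing that the normalised Cohen--Lenstra series of $R$ is an entire function.
\end{abstract}

\section{Introduction}

Counting finite modules with weight $1/|\Aut Q|$ goes back to Hall and to Cohen and Lenstra \cite{cl}. Over a discrete valuation ring the total is Euler's product $\prod_i(1-q^i)^{-1}$, where $1/q$ is the size of the residue field. For singular curves the subject is recent. Huang \cite{hu} dealt with the node, and asked whether the generating function by length, divided by that of the normalisation, is entire for every plane curve singularity. Double points were studied by Huang and Jiang \cite{hj} and by Chern and Huang \cite{ch}; here the Rogers--Ramanujan identities and their relatives appear. Huang, Jiang and Oblomkov \cite{hjo} then expressed the volume of $y^a=x^b$, for coprime $a,b$, as a multiple sum, and predicted a product formula for it. This formula was proved by Huang, Lau and Ono \cite{hlo}, using the compositional rational shuffle theorem. One clause of the ``master polynomial'' conjecture in \cite[\S1.1]{hjo} goes much further: it says that the volume of \emph{any} plane curve singularity is an infinite product with periodic exponents. No candidate for the product is given there.

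In this paper we answer Huang's question affirmatively (Theorem~\ref{entire}), and we find and prove the product formula for every reduced plane curve singularity over a finite field (Theorem~\ref{main}). There is no restriction on the number of Puiseux pairs, the number of branches, their fields of definition or the characteristic. We do not use the theorem of \cite{hlo}, which comes out as a special case. We do not consider the other clauses of the master polynomial conjecture.

Fayers \cite{fa} describes core multipartitions as nested families of beta-sets, on which the affine symmetric group acts. Such families appear twice. First we sort lattices according to graded subspaces which resemble a nested family of $(a,b)$-cores. Then we solve the resulting recursion by an alternating sum over the affine symmetric group, which Fayers's description lets us write as a sum over $(a\,|\,1,\dots,a)$-cores. In the limit this sum factorises, by Macdonald's identity.

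Some of the intermediate steps have close relatives in the literature. Our decomposition of the set of lattices extends the one in \cite{hjo}, and we analyse it by a transversality argument in the style of Goresky, Kottwitz and MacPherson \cite{gkm}. For lattices of rank one, the resulting lattice path recursion is due to Kivinen and Tsai \cite{kt}, building on Waldspurger \cite{wa}. Cabling formulae for lattice counts are also the subject of the recent preprints \cite{ob,mp}, and we claim no priority for that step. We prove the form of it that we need from scratch.

\section{Definitions and basic results}

\subsection{Standard notation}

Throughout, $\F$ is a field with $L$ elements, $q=1/L$, and $\dim$ means dimension over $\F$. We write $(u;p)_n=\prod_{i=0}^{n-1}(1-up^i)$ and $(p)_n=(p;p)_n$, and we abbreviate a product of such symbols as $(u_1,u_2,\dots;p)_n$. A \emph{sequence} $\sigma=(\sigma_n)_{n\in\Z}$ is a sequence of complex numbers with $\sigma_n=0$ for $n<0$. For $u=(u_0,\dots,u_{a-1})\in\Z^a$, let $\ep(u)$ be the sign of the map $i\mapsto u_i$ on $\Z/a\Z$ if this map is a permutation, and $0$ otherwise.

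\subsection{Core multipartitions}\label{coresec}

The \emph{$j$-shifted beta-set} of a partition $\la$ is $\{\la_i-i+j\mid i\ge1\}$. The partition is an \emph{$a$-core} if this set is closed under subtracting $a$. Given a multipartition $\la=(\la^{(1)},\dots,\la^{(a)})$, put $\la^{(0)}=\la^{(a)}$, and let $B_j$ be the $j$-shifted beta-set of $\la^{(j)}$. By \cite[\S2.4]{fa}, $\la$ is an \emph{$(a\,|\,1,\dots,a)$-core} if and only if
\[
B_0\subset B_1\subset\dots\subset B_a=B_0+a.
\]
The reader may take this as the definition. We write $\cC(a)$ for the set of these multipartitions.

For $\la\in\cC(a)$ and $0\le j<a$, let $u_j$ be the unique element of $B_{j+1}\setminus B_j$. The $u_j$ are the least integers outside $B_0$ in each residue class modulo $a$, so they form the $a$-set of $\la^{(0)}$ in the sense of \cite[\S4.1]{fa}. Hence $\la\mapsto u$ is a bijection from $\cC(a)$ to the set of $u\in\Z^a$ with $\ep(u)\ne0$ and $\sum_j(u_j-j)=0$; that is, to the affine symmetric group. We put $\ep(\la)=\ep(u)$. Comparing $B_j$ with $\Z_{<j}$ gives
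\begin{equation}\label{sizes}
|\la^{(j+1)}|-|\la^{(j)}|=u_j-j,\qquad|\la^{(0)}|=\frac1{2a}\sum_j(u_j^2-j^2).
\end{equation}

Now suppose $\kappa>a$ is coprime to $a$, and put $h_j=\lfloor j\kappa/a\rfloor$. Define an operator on sequences by
\[
(\mathsf C_{a,\kappa}(q)\,\sigma)_n=\sum_{\la\in\cC(a)}\ep(\la)\prod_{j=1}^aq^{(h_j-h_{j-1})|\la^{(j)}|}\,\sigma_{n+|\la^{(j)}|-|\la^{(j-1)}|}.
\]
We need a second operator to deal with extensions of the residue field. For $e\ge1$, $\zeta=\exp(2\pi\mathrm i/e)$ and $0<p<1$, put
\[
(\mathsf N_e(p)\,\sigma)_n=\sum_{l_0+\dots+l_{e-1}=0}\ \prod_{j=0}^{e-1}\zeta^{jl_j}p^{l_j^2/2}\sigma_{n+l_j}.
\]
Both sums are finite, and $\mathsf C_{1,\kappa}(q)$ and $\mathsf N_1(p)$ are the identity. Finally, define
\[
\theta_{a,\kappa}(q)=(q^\kappa)_\infty^{a-1}\prod_{0\le i<j<a}(q^{h_j-h_i},q^{\kappa-h_j+h_i};q^\kappa)_\infty,\qquad\eta_e(p)=\frac{(p)_\infty^e}{(p^e)_\infty}.
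\]

\begin{lemma}\label{rewrite}
We have
\[
(\mathsf C_{a,\kappa}(q)\,\sigma)_n=\sum_{l_0+\dots+l_{a-1}=0}\ep\bigl((i+\kappa l_i)_i\bigr)\prod_{i=0}^{a-1}q^{(\kappa l_i^2+2il_i)/2a}\,\sigma_{n+l_i}.
\]
\end{lemma}

\begin{proof}
The map $j\mapsto i=\kappa j-ah_j$ permutes $\{0,\dots,a-1\}$. Put $u_j=j+l_i$. Then $i+\kappa l_i\equiv\kappa u_j\pmod a$, so the sign in the sum is $\ep(u)$. The exponent of $q$ is
\begin{equation}\label{expo}
\frac\kappa{2a}\sum_j(u_j^2-j^2)-\sum_jh_j(u_j-j),
\end{equation}
which equals $\sum_{j=1}^a(h_j-h_{j-1})|\la^{(j)}|$ by \eqref{sizes}.
\end{proof}

\begin{lemma}\label{limits}
Suppose $\sigma_n\to\sigma_\infty$ as $n\to\infty$. Then $(\mathsf C_{a,\kappa}(q)\sigma)_n\to\theta_{a,\kappa}(q)\sigma_\infty^a$ and $(\mathsf N_e(p)\sigma)_n\to\eta_e(p)\sigma_\infty^e$.
\end{lemma}

\begin{proof}
Since $h_j-h_{j-1}\ge1$, dominated convergence applies to both sums. So it suffices to evaluate them with every factor $\sigma_m$ replaced by $1$. Macdonald's identity \cite{mac1} in type $A_{a-1}$ states that
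\[
\sum_u\ep(u)\,p^{\sum_j(u_j^2-j^2)/2a}\prod_jX_j^{u_j-j}=(p)_\infty^{a-1}\prod_{i<j}(X_i/X_j,\,pX_j/X_i;p)_\infty,
\]
summing over $u\in\Z^a$ with $\sum_j(u_j-j)=0$. By \eqref{expo}, taking $p=q^\kappa$ and $X_j=q^{-h_j}$ gives the first limit.

For the second, let $\vartheta(X;p)=\sum_l(-X)^lp^{l^2/2}$. Jacobi's triple product gives $\prod_j\vartheta(\zeta^jX;p)=\eta_e(p)\,\vartheta(X^e;p^e)$, and we take constant terms in $X$.
\end{proof}

\subsection{The Hall algebra}\label{hallsec}

Let $\cO=\F\ps y$. The \emph{Hall algebra} is the complex vector space with basis the isomorphism classes $[Q]$ of finite $\cO$-modules. The product $[Q_1]*[Q_2]$ is the mean, over $\Ext^1(Q_1,Q_2)$, of the class of the middle term. Since $|\Hom(Q_1,Q_2)|=|\Ext^1(Q_1,Q_2)|$, the elements $[Q]/|\Aut Q|$ multiply by the usual Hall numbers.

For a partition $\mu$ of $\dim Q$, let $\pi_\mu(Q)$ be the number of flags of submodules of $Q$ with subquotients of dimensions $\mu_1,\mu_2,\dots$. Let $m_\mu$ be the monomial symmetric function. We use the following standard fact \cite[Chapters II and III]{mac2}: the map
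\begin{equation}\label{hl}
[Q]\longmapsto\sum_\mu\pi_\mu(Q)\,m_\mu
\end{equation}
is an isomorphism from the Hall algebra to the algebra of symmetric functions. (The image of $[Q]$ is a modified Hall--Littlewood function.) It sends $[\cO/y^n]$ to the $n$th complete symmetric function, so these classes are free commuting generators.

A function $f$ on isomorphism classes is \emph{multiplicative} if it extends to an algebra homomorphism to $\mathbb C$. The constant function $1$ is an example. For such $f$, define
\[
A_f(t)=\sum_{n\ge0}f(\cO/y^n)\,t^n,\qquad D_f(t)=\sum_{n\ge0}\frac{(-t)^nq^{n(n+1)/2}}{(q)_n}f(\F^n).
\]

\begin{lemma}\label{hall}
If $f$ is multiplicative, then $A_f(t)=D_f(t)/D_f(Lt)$, and
\[
\sum_{M\subseteq\cO^n}f(\cO^n/M)\,t^{\dim\cO^n/M}=\prod_{i=0}^{n-1}A_f(L^it),
\]
summing over submodules of finite codimension.
\end{lemma}

\begin{proof}
Let $Y(t)=\sum_Qf(Q)t^{\dim Q}/|\Aut Q|$. The M\"obius function of the submodule lattice of $Q$ is $(-1)^mL^{m(m-1)/2}$ if $Q=\F^m$, and $0$ otherwise. Hence $Y(t)D_f(t)=1$. Sorting homomorphisms $\cO^n\to Q$ by their images shows that $Y(L^nt)$ is $Y(t)$ times the sum in the lemma. So this sum is $D_f(t)/D_f(L^nt)$. For $n=1$ it is also $A_f(t)$, and the result follows.
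\end{proof}

\subsection{Curves and lattices}

A \emph{plane curve singularity} is a reduced ring $R=\F\ps{x,y}/(F)$, where $F$ is a non-zero non-unit. Its \emph{branches} are the rings defined by the irreducible factors $F_j$ of $F$. After a change of coordinates we may, and will, assume that $x$ is non-zero on each branch. Let $S=\prod_jS_j$ be the normalisation, $K=\prod_jK_j$ the total ring of fractions, $r_j$ the degree over $\F$ of the residue field of $S_j$, and $\delta=\dim S/R$. Define
\begin{gather*}
Z_R(t)=\sum_Q\frac{t^{\dim Q}}{|\Aut Q|},\qquad Z_{R,n}(t)=\sum_{M\subseteq R^n}(q^nt)^{\dim R^n/M},\\
\Pi_n(t)=\prod_j\prod_{i=1}^n\bigl(1-(q^it)^{r_j}\bigr).
\end{gather*}
Here $Q$ runs over isomorphism classes of finite $R$-modules, and $M$ over submodules of finite codimension. We call $Z_R(t)$ the \emph{Cohen--Lenstra series} and $Z_R(1)$ the \emph{volume}. The corresponding series for $S$ is $1/\Pi_\infty(t)$ \cite{cl}.

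Suppose $V=\bigoplus_jK_j^{n_j}$. An \emph{$R$-lattice} in $V$ is a finitely generated $R$-submodule $M$ with $KM=V$. Call $M$ \emph{standard} if $SM=\bigoplus_jS_j^{n_j}$. If $\mathfrak c$ is the conductor of $R$, then $\mathfrak cSM\subseteq M$, so there are only finitely many standard lattices. We define an element of the Hall algebra by
\[
\nu(V)=\sum_{M\text{ standard}}[M/xM]=\sum_{[M]}\frac{[M/xM]}{\vol\Aut M}.
\]
The second sum is over isomorphism classes of $R$-lattices in $V$, and Haar measure on $\Aut V$ gives $\prod_j\GL_{n_j}(S_j)$ volume $1$. The two sums agree because the standard lattices in a class form one orbit of this compact group. We write $s_n(R)$ for the number of standard lattices in $K^n$.

\begin{lemma}\label{union}
Suppose $V=V_1\oplus V_2$, where $V_1$ and $V_2$ involve no common branch. Let $I=\sum n_in_j\dim\F\ps{x,y}/(F_i,F_j)$, summing over the branches $i$ of $V_1$ and $j$ of $V_2$. Then $\nu(V)=L^I\,\nu(V_1)*\nu(V_2)$.
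\end{lemma}

\begin{proof}
A lattice $M$ is given by $M_1=M\cap V_1$, its image $M_2$ in $V_2$, and an element of $\Hom(M_2,V_1/M_1)=\Ext^1_{\F\ps{x,y}}(M_2,M_1)$. This group is the cokernel of the map $\beta\mapsto y\beta-\beta y$ on $\Hom_{\F\ps x}(M_2,M_1)$, with $\beta$ appearing as the off-diagonal block of $y$ on $M$. The determinant of this map is a resultant of valuation $I$, so the group has order $L^I$. If $\beta$ is uniformly distributed, then so is the class of $M/xM$ as an extension of $M_2/xM_2$ by $M_1/xM_1$. The result follows from the orbit--stabiliser theorem for $\Aut M_1\times\Aut M_2$.
\end{proof}

\section{Convergence}

In this section we answer Huang's question.

\begin{thm}\label{entire}
For every plane curve singularity $R$, the power series $\Pi_\infty(t)Z_R(t)$ has infinite radius of convergence. In particular $Z_R(1)$ is finite. Moreover, $Z_{R,n}(1)\to Z_R(1)$ as $n\to\infty$.
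\end{thm}

We sort modules by their number of generators $m$. The contribution of each $m$ turns out to be a rational function whose numerator has degree linear in $m$, and coefficients of size roughly $q^{m^2/2}$ at most. The first lemma is close to results in \cite{hj}; we include the short proof.

\begin{lemma}\label{zeta}
\begin{enumerate}
\item $\Pi_n(t)Z_{R,n}(t)$ is a polynomial of degree at most $Cn$, where $C$ depends only on $R$.
\item $Z_{R,n}(1)=q^{\delta n^2}s_n(R)/\Pi_n(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use additive Haar measures giving $S$ volume $1$. A lattice $M'\subseteq R^n$ equals $gM$ with $M$ standard precisely for those $g$ with $gS^n=SM'$. These $g$ form a coset of $\GL_n(S)$, of measure $\Pi_n(1)q^{n\dim S^n/gS^n}$. Hence
\begin{equation}\label{integral}
Z_{R,n}(t)=\frac1{\Pi_n(1)}\sum_{M\text{ standard}}(q^nt)^{\dim S^n/M-\delta n}\int_{\Hom(M,R^n)}t^{\dim S^n/gS^n}\,dg.
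\end{equation}

(1) We have $\mathfrak c\Mat_n(S)\subseteq\Hom(M,R^n)\subseteq\Mat_n(S)$. So the integral is a finite sum of products, over the branches, of integrals over cosets $g_0+\varpi^c\Mat_n(S_j)$, where $\varpi$ is a uniformiser and $\mathfrak cS_j=\varpi^cS_j$. By Smith normal form we may take $g_0$ diagonal, with $n-m$ entries of valuation less than $c$ and $m$ entries zero. On this coset the determinant of the upper left block has constant valuation, and its Schur complement is uniformly distributed in $\varpi^c\Mat_m(S_j)$. So the integral over the coset is a monomial of degree at most $r_jcn$ divided by $\prod_{i=1}^m(1-(q^it)^{r_j})$. Since also $\dim S^n/M\le n\dim S/\mathfrak c$, the claim follows.

(2) Let $M^\vee=\Hom(M,R)$. Since $R$ is Gorenstein, $\vol(M)\vol(M^\vee)=\vol(R^n)^2=q^{2\delta n}$. At $t=1$ each summand in \eqref{integral} is therefore $L^{\delta n^2}\vol(M)^n\vol(M^\vee)^n=q^{\delta n^2}$.
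\end{proof}

Let $Z^{(m)}(t)$ be the part of $Z_R(t)$ coming from modules with $\dim Q/(x,y)Q=m$.

\begin{lemma}\label{decay}
The coefficient of $t^N$ in $Z^{(m)}(t)$ is at most $8^Nq^{m(m+1)/2}$.
\end{lemma}

\begin{proof}
We bound the corresponding sum over all $\F\ps{x,y}$-modules. There are at most $2^N$ choices for the underlying $\F\ps x$-module $Q$, and for each one $|\End Q|/|\Aut Q|\le2^N$. So it suffices to show that a uniformly random $y\in\End Q$ has corank $m$ on $Q/xQ$ with probability at most $2^Nq^{m(m+1)/2}$.

In a suitable basis the matrix of $y$ on $Q/xQ$ has independent entries, and those on or above the diagonal are uniform. Corank $m$ means that exactly $m$ columns $j_1<\dots<j_m$ lie in the span of the preceding columns. There are at most $2^N$ choices for these positions. The columns before $j_i$ span a space of dimension $j_i-i$, while column $j_i$ has at least $L^{j_i}$ equally likely values. So each choice has probability at most $q\cdot q^2\cdots q^m$.
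\end{proof}

\begin{proof}[Proof of Theorem \ref{entire}]
If $Q$ needs exactly $m\le n$ generators, then $n$ random elements generate it with probability $(q)_n/(q)_{n-m}$. Hence
\begin{equation}\label{triang}
Z_{R,n}(t)=\sum_{m=0}^n\frac{(q)_n}{(q)_{n-m}}Z^{(m)}(t).
\end{equation}
So $Z^{(m)}$ is a linear combination of $Z_{R,0},\dots,Z_{R,m}$. By Lemma~\ref{zeta}(1), $p_m(t)=\Pi_m(t)Z^{(m)}(t)$ is a polynomial of degree at most $C'm$, with $C'$ independent of $m$. As formal power series,
\[
\Pi_\infty(t)Z_R(t)=\sum_{m\ge0}p_m(t)\,\Pi_\infty(t)/\Pi_m(t).
\]
Take $T\ge1$ and put $B=\prod_j\prod_{i\ge1}(1+(q^iT)^{r_j})$. Only the coefficients of $Z^{(m)}$ in degrees up to $C'm$ contribute to $p_m$. So by Lemma~\ref{decay}, on the disc $|t|\le T$ the $m$th term is bounded by
\[
B^2(C'm+1)(8T)^{C'm}q^{m(m+1)/2}.
\]
This is summable, so the series is entire. Since $\Pi_\infty$ has no zeros in $|t|<L$, the series $Z_R(t)$ converges at $t=1$. The last statement follows from \eqref{triang} by dominated convergence.
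\end{proof}

\section{The volume}

\subsection{The product formula}\label{statesec}

We begin by attaching numerical data to a branch. Suppose $K$ is a field, with valuation $v$, and regard its residue field as a subfield of $K$. We construct triples $(\F_i,x_i,y_i)$ such that $K$ is the fraction field of its subring $\F_i\ps{x_i,y_i}$, starting with $(\F,x,y)$. Put $q_i=1/|\F_i|$ and $N_i=[K:\F_i\lau{x_i}]$.

If $N_{i-1}=1$ we stop. Otherwise $y_{i-1}\ne0$, and we write $v(x_{i-1})/v(y_{i-1})=a_i/b_i$ in lowest terms. Choose $\alpha,\beta\in\Z$ with $a_i\alpha+b_i\beta=1$, taking $\beta=0$ if $a_i=1$. Let $\omega$ be the residue of the unit $w=y_{i-1}^{a_i}/x_{i-1}^{b_i}$, and put
\[
\F_i=\F_{i-1}(\omega),\qquad x_i=x_{i-1}^\alpha y_{i-1}^\beta,\qquad y_i=w-\omega,\qquad e_i=[\F_i:\F_{i-1}].
\]
Then $N_i=N_{i-1}/(a_ie_i)$. An infinite run of steps with $a_i=e_i=1$ would expand some $y_j$ as a power series in $x_j$ over $\F_j$, forcing $N_j=1$. So the process stops, after $g$ steps say. Define
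\[
\kappa_0=1,\qquad\kappa_i=a_i\kappa_{i-1}+b_i.
\]
Then $\kappa_i$ is greater than $a_i$ and coprime to it. Now we can state our main result.

\begin{thm}\label{main}
Suppose $R$ is a plane curve singularity over $\F$.
\begin{enumerate}
\item $Z_{R,n}(1)$ and $Z_R(1)$ are the products of the corresponding quantities for the branches.
\item If $R$ is a branch, then the sequence $(Z_{R,n}(1))_n$ is obtained from $(1/(q)_n)_n$ by applying $\mathsf N_{e_i}(q_{i-1}^{\kappa_i})\circ\mathsf C_{a_i,\kappa_i}(q_{i-1})$ for $i=1,\dots,g$ in turn.
\item If $R$ is a branch, then
\[
\sum_Q\frac1{|\Aut Q|}=\frac1{(q)_\infty^{N_0}}\prod_{i=1}^g\Bigl(\theta_{a_i,\kappa_i}(q_{i-1})^{e_i}\,\eta_{e_i}(q_{i-1}^{\kappa_i})\Bigr)^{N_i}.
\]
\end{enumerate}
In particular, the volume of any plane curve singularity has the form $\prod_{m\ge1}(1-q^m)^{-\rho(m)}$ for a periodic function $\rho$ with integer values.
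\end{thm}

If $R$ is geometrically irreducible then every $e_i$ is $1$, and the product is simply
\[
(q)_\infty^{-N_0}\prod_{i=1}^g\theta_{a_i,\kappa_i}(q)^{N_i}.
\]
The exponents are then unchanged by extending $\F$. For $y^a=x^b$ with $a,b$ coprime we get $\theta_{a,a+b}(q)/(q)_\infty^a$, which is the theorem of \cite{hlo}.

\begin{eg}
Take $L$ odd, $x=\tau^4$ and $y=\tau^6+\tau^7$. This branch has two Puiseux pairs. We find $(a_1,b_1)=(2,3)$ and $(a_2,b_2)=(2,1)$, so $\kappa_1=5$ and $\kappa_2=11$. The volume is
\[
\frac{(q^2,q^3,q^5;q^5)_\infty^2\,(q^5,q^6,q^{11};q^{11})_\infty}{(q)_\infty^4}.
\]
After the first step, the sequence in (2) has $\sigma_0=1$, $\sigma_1=(1+q)/(q)_1$ and $\sigma_2=(1+q+q^2+q^4)/(q)_2$. In the second step with $n=1$, only $(\varnothing,\varnothing)$, $((1),\varnothing)$ and $(\varnothing,(1))$ contribute, so $Z_{R,1}(1)=\sigma_1^2-(q^5+q^6)\sigma_0\sigma_2$. Since $\delta=8$, Lemma~\ref{zeta}(2) gives
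\[
s_1(R)=L^8+3L^7+4L^6+4L^5+4L^4+3L^3+2L^2+L+1.
\]
This is the number of points of the local compactified Jacobian. Its value at $L=1$ is $23$, the Euler characteristic found by Piontkowski \cite{pi}.
\end{eg}

To prove the theorem we follow a multiplicative function through one step of the construction.

\medskip
\noindent\textbf{Notation for Sections \ref{cellsec}--\ref{detsec}.}
We fix a multiplicative function $f$, coprime positive integers $a,b$, and integers $\alpha,\beta$ with $a\alpha+b\beta=1$. We write $A_k$ and $D_k$ for the coefficients of $A_f$ and $D_f$, and we put $E=\F\lau y$. Given $x$, we put $z=x^\alpha y^\beta$ and $w=y^ax^{-b}$, so that
\begin{equation}\label{toric}
x=z^aw^{-\beta},\qquad y=z^bw^\alpha.
\end{equation}

\subsection{A linear version of simultaneous cores}\label{cellsec}

Take $d\ge1$, $V=E^{bd}$ and $G=\GL(V)$. A \emph{lattice} now means an $\cO$-lattice in $V$. For lattices $M,M'$ put $f(M,M')=f(M/M')$ if $M'\subseteq M$, and $f(M,M')=0$ otherwise.

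A \emph{chain} is a decreasing family of lattices $\cL=(\cL_i)_{i\in\Z}$ with $\dim\cL_i/\cL_{i+1}=d$ and $y\cL_i=\cL_{i+b}$. The group $G$ ac<br>ts transitively on chains. Let $X(\cL)$ be the set of $x\in G$ with $x\cL_i=\cL_{i+a}$ for all $i$. For such $x$, let $\bar w$ be the automorphism of $\cL_0/\cL_1$ induced by $w$.

Call $x\in G$ \emph{pure} if all its eigenvalues have valuation $a/b$, where $y$ has valuation $1$. Then $R_x=\cO[z,w,w^{-1}]$ is finite over $\cO$. Elements of $X(\cL)$ are pure. Conversely, if $x$ is pure, then by \eqref{toric} the chains with $x\in X(\cL)$ are the families $(z^i\Lambda)_i$ with $\Lambda$ an $R_x$-stable lattice.

Fix a chain $\cL$. Let $P$ be its stabiliser, and $U\le P$ the subgroup acting trivially on every $\cL_i/\cL_{i+1}$. We identify $V$ with $\F\lau T^d$ so that $y=T^b$ and $\cL_i=T^i\F\ps T^d$. Then $X(\cL)=T^aP$. Let $\fg_j$ be the space of $E$-linear maps that are homogeneous of degree $j$ in $T$, so that $U=1+\prod_{j>0}\fg_j$.

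Each $x\in X(\cL)$ has a leading term $x_0\in\fg_a$, with corresponding operators $z_0,w_0$, and $xU=x_0U=Ux_0$. Using $z_0$ to identify the graded pieces of $V$, we see from \eqref{toric} that the conjugacy class of $\bar w$ determines $x_0$ up to conjugation by graded elements of $P$.

\begin{propn}\label{cells}
For $x\in X(\cL)$ and $\ell\ge0$, the sum
\[
\sum_{R_xM=\cL_0,\ \dim\cL_0/M=\ell}f(M,xM)
\]
depends only on $\ell$ and the conjugacy class of $\bar w$. It vanishes for $\ell>abd^2$.
\end{propn}

\begin{proof}
Given a lattice $M$, let $M_0$ be its graded lattice of leading terms, with pieces $V_i\subseteq T^i\F^d$. Lifting a homogeneous basis of $M_0$ shows that the lattices with given $M_0$ form the orbit $UM_0$. By Nakayama's Lemma, $R_xM=\cL_0$ if and only if
\begin{equation}\label{gen}
V_i=0\text{ for }i<0,\quad\text{and }V_0\text{ generates }\F^d\text{ under }\bar w.
\end{equation}
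If $xM\subseteq M$, then $x_0V_i\subseteq V_{i+a}$ and $yV_i\subseteq V_{i+b}$. For $i\ge abd$ there are $d$ monomials in $x_0,y$ of degree $i$ with successive ratios $w_0$. So \eqref{gen} gives $V_i=T^i\F^d$, which proves the vanishing.

For the first statement it suffices to show that, when $M_0$ satisfies \eqref{gen},
\begin{equation}\label{equi}
\sum_{M\in UM_0}f(M,xM)=\sum_{M'\in Ux_0M_0}f(M_0,M'),
\end{equation}
since the right-hand side involves only $x_0$.

Let $\mathfrak s_j=\fg_j\cap\End M_0$. We claim that for $j>0$ the map
\[
\fg_j\oplus\mathfrak s_j\to\fg_j,\qquad(\xi,\xi')\mapsto\xi-x_0^{-1}\xi x_0+\xi'
\]
is surjective. The constant term of the trace over $E$ pairs $\fg_j$ perfectly with $\fg_{-j}$. Suppose $\chi\in\fg_{-j}$ annihilates the image. Then $\chi$ commutes with $x_0$. It also annihilates the graded algebra $\End M_0$, and so lies in $y\End M_0$. Hence $\chi V_0\subseteq V_{-j}=0$. Since $\chi$ commutes with $w_0$ and $z_0$, \eqref{gen} gives $\chi=0$, and the claim is proved.

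Now take independent Haar-random elements $g=1+\sum\xi_j$ of $U$ and $g'=1+\sum\xi'_j$ of the stabiliser of $M_0$ in $U$. The degree $j$ part of $x^{-1}g^{-1}xgg'$ is $\xi_j-x_0^{-1}\xi_jx_0+\xi_j'$ plus a function of the $\xi_i,\xi'_i$ with $i<j$. By the claim, $x^{-1}g^{-1}xgg'$ is Haar-random in $U$. So $g^{-1}xgM_0$ is uniformly distributed in $xUM_0=Ux_0M_0$, a set of the same size as $UM_0$. Since $f(gM_0,xgM_0)=f(M_0,g^{-1}xgM_0)$, we obtain \eqref{equi}.
\end{proof}

\begin{rmk}
For a graded lattice which contributes to the sum, the sets $\{i\mid\dim V_i<m\}$ for $m=1,\dots,d$ are nested, and closed under subtracting both $a$ and $b$. By \cite[\S2.4]{fa} they are the shifted beta-sets of a core multipartition (with modulus $0$) whose components are $(a,b)$-cores. For $d=1$ there is one orbit for each $(a,b)$-core.
\end{rmk}

We write $c_\ell(\bar w)$ for the sum in Proposition~\ref{cells}, and $c=\sum_\ell c_\ell$. For each $d$ this is a class function on $\GL_d(\F)$.

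\subsection{Permutation characters}

For a partition $\mu$ of $d$, write $\pi_\mu$ also for the permutation character of $\GL_d(\F)$ on flags of type $\mu$. Let $\cU$ be the span of these characters. It is well known that $\cU$ is also the span of the irreducible constituents of $\pi_{(1^d)}$ \cite[Chapter IV]{mac2}. Hence a class function lies in $\cU$ if it is a sum of functions each of which is right-invariant under some Borel subgroup.

A \emph{refined chain} of type $\mu$ is a chain together with a flag of type $\mu$ in each subquotient, compatible with multiplication by $y$. For a function $\Phi$ on $X(\cL)$ and $\gamma\in\GL_d(\F)$, let $\langle\Phi\rangle(\gamma)$ be the mean of $\Phi$ over those $x$ for which $\bar w$ is conjugate to $\gamma$.

\begin{lemma}\label{average}
Let $\mathcal Y$ be the set of all lattices, or of all refined chains of a given type. Suppose $\Theta$ is a $G$-invariant function on $\mathcal Y\times\mathcal Y$, and $Y\subseteq\mathcal Y$ is finite and $P$-stable. If $\Phi(x)=\sum_{\cF\in Y}\Theta(\cF,x\cF)$, then $\langle\Phi\rangle\in\cU$.
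\end{lemma}

\begin{proof}
Let $p(\gamma)\in P$ act as $\gamma$ in degrees divisible by $b$, and trivially in other degrees. Since $a$ and $b$ are coprime, the element $x=T^ap(\gamma)$ has $\bar w=\gamma^{-1}$. As $\Phi$ is invariant under conjugation by $P$,
\[
\langle\Phi\rangle(\gamma^{-1})=\sum_{\cF\in Y}\int_U\Theta(\cF,T^ap(\gamma)u\cF)\,du,
\]
where $U$ has volume $1$. Some basis of $V$ splits both $\cF$ and $\cL$, and taking its leading terms shows that $U\cF$ contains a graded member $\cF_0$. The lattices of $\cF_0$ and their multiples by powers of $y$ cut out a flag in degree $0$. If $\gamma'$ preserves this flag, then $p(\gamma')$ fixes $\cF_0$, and so preserves $U\cF$. Each integral is therefore right-invariant, as a function of $\gamma$, under a Borel subgroup. Since $\cU$ is stable under $\gamma\mapsto\gamma^{-1}$, the result follows.
\end{proof}

\begin{propn}\label{unip}
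The function $c$ lies in $\cU$. Its value at a unipotent Jordan block equals its mean over $\GL_d(\F)$.
\end{propn}

\begin{proof}
For a class function $\chi$ and $m\ge0$, define
\[
\mathsf Z_m\chi=\Bigl\langle x\mapsto\sum_\Lambda\chi\bigl(w|_{\Lambda/z\Lambda}\bigr)\Bigr\rangle,
\]
summing over $R_x$-stable lattices $\Lambda\subseteq\cL_0$ of codimension $m$. Then $\mathsf Z_0$ is the identity. An $R_x$-stable lattice $\Lambda$ together with a $w$-stable flag in $\Lambda/z\Lambda$ is the same thing as a refined chain $\cF$ such that $x\cF$ is $\cF$ shifted by $a$. So Lemma~\ref{average} gives $\mathsf Z_m\pi_\mu\in\cU$, and thus $\mathsf Z_m\cU\subseteq\cU$.

Now let $\Phi_\ell(x)=\sum f(M,xM)$, summing over all $M\subseteq\cL_0$ of codimension $\ell$. Sorting these by $\Lambda=R_xM$ gives
\[
\langle\Phi_\ell\rangle=c_\ell+\mathsf Z_1c_{\ell-1}+\dots+\mathsf Z_\ell c_0.
\]
The left-hand side lies in $\cU$ by Lemma~\ref{average}, so $c_\ell\in\cU$ by induction on $\ell$. Finally, each $\pi_\mu$ has mean $1$, and takes the value $1$ at a unipotent Jordan block.
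\end{proof}

Next we apply this to curves. Suppose $V=\bigoplus_jK_j^{n_j}$, with $v(x)/v(y)=a/b$ on every branch. Then $x$ is pure and $R_x\subseteq S$. Sorting the standard lattices $M$ by $\Lambda=R_xM$ gives
\begin{equation}\label{descent}
f(\nu(V))=\sum_\Lambda c\bigl(w|_{\Lambda/z\Lambda}\bigr),
\end{equation}
where $\Lambda$ runs over the standard $R_x$-lattices.

Define $f'=q^{ab\,d(d-1)/2}c$ on $\GL_d(\F)$, and $f'=1$ for $d=0$. Given a non-zero $\omega$ algebraic over $\F$, define a function on finite $\F(\omega)\ps{y'}$-modules by
\[
f'_\omega(Q)=f'\bigl((\omega+y')|_Q\bigr),
\]
where $Q$ is regarded as a vector space over $\F$.

\begin{propn}\label{mult}
Each $f'_\omega$ is multiplicative. If $e=[\F(\omega):\F]$ and $\zeta=\exp(2\pi\mathrm i/e)$, then
\[
D_{f'_\omega}(t^e)=\prod_{j=0}^{e-1}D_{f'_1}(\zeta^jt),
\]
where the series on the left is defined using the field $\F(\omega)$.
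\end{propn}

\begin{proof}
First take $\omega=1$. Given a partition $\mu$, make $V_j=\F\lau\tau$ into the field of a branch by setting $w=1+\tau$ and $z=\tau^{\mu_j}(1+\tau^j)$ in \eqref{toric}. In the coordinates $(z,y')=(z,w-1)$ these branches are distinct and smooth. Write $\nu'$ for $\nu$ formed in these coordinates. Then $\nu'(V_j)$ is the class $[\mu_j]$ of the cyclic module of dimension $\mu_j$.

In the coordinates $(x,y)$, with weights $a,b$, the equation of the $j$th branch has initial form $(y^a-x^b)^{\mu_j}$. So up to a unit it is $z^{ab\mu_j}$ times the equation in $(z,y')$. The intersection number of branches $i$ and $j$ is therefore larger by $ab\mu_i\mu_j$ in the coordinates $(x,y)$ than in $(z,y')$.

By \eqref{descent} we have $f(\nu(V))=c(\nu'(V))$, both for $V=V_j$ and for $V=\bigoplus_jV_j$. Applying Lemma~\ref{union} in both coordinate systems, we get
\[
c([\mu_1]*[\mu_2]*\cdots)=L^{ab\sum_{i<j}\mu_i\mu_j}\prod_jc([\mu_j]).
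\]
So $f'_1$ respects products of the free generators, and is multiplicative.

By \eqref{hl}, there is a homomorphism $\chi$ from the symmetric functions to $\mathbb C$ such that $f'=\sum_\mu\chi(m_\mu)\pi_\mu$ on unipotent elements. The $\pi_\mu$ are linearly independent there, and $f'\in\cU$, so this formula holds on all of $\GL_d(\F)$. For general $\omega$, the $\F$-subspaces of $Q$ stable under $\omega+y'$ are exactly the $\F(\omega)\ps{y'}$-submodules. Hence
\[
f'_\omega(Q)=\sum_\mu\chi(m_{e\mu})\pi_\mu(Q),
\]
with dimensions now taken over $\F(\omega)$. The map $m_\mu\mapsto m_{e\mu}$ is the ring homomorphism which raises each variable to the $e$th power. So $f'_\omega$ is multiplicative, and $A_{f'_\omega}(t^e)=\prod_jA_{f'_1}(\zeta^jt)$. The last statement follows from Lemma~\ref{hall}, since a power series $D$ with constant term $1$ is determined by $D(t)/D(L^et)$.
\end{proof}

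\subsection{Lattice paths}

We now compute $f'_1$ on cyclic modules. An \emph{excursion} of length $n$ is a list $0=v_0,v_1,\dots,v_n=0$ of non-negative integers with $v_i=v_{i-1}-a+bk_i$ for integers $k_i\ge0$. Its \emph{weight} is $\prod_{i=1}^nq^{v_{i-1}/b}A_{k_i}$. The length is always a multiple of $b$. Let $W_d$ be the total weight of the excursions of length $bd$.

\begin{propn}\label{paths}
$A_{f'_1}(t)=\sum_{d\ge0}W_d\,(L^{a(b-1)/2}t)^d$.
\end{propn}

\begin{proof}
A \emph{polygon} will mean a convex path from $(0,0)$ to a point $(n,m)$, with integer vertices and non-negative slopes. For a polygon $\Gamma$ put
\[
J(\Gamma)=\int f(\cO^n,x\cO^n)\,dx.
\]
The integral is over those $x\in\GL_n(E)$ for which the valuations of the eigenvalues are the slopes of $\Gamma$, and $\GL_n(\cO)$ has volume $1$.

Let $\Gamma_d$ be the segment ending at $(bd,ad)$. We first show that $J(\Gamma_d)$ is the mean of $c$. Let $H(M,\cL)$ be the integral of $f(M,xM)$ over those $x\in X(\cL)$ with $R_xM=\cL_0$. For fixed $M$, each pure $x$ occurs for exactly one chain, so $\sum_\cL H(M,\cL)=J(\Gamma_d)$. For fixed $\cL$ we have $\sum_MH(M,\cL)=\int_{X(\cL)}c(\bar w)\,dx$. Since $H$ is $G$-invariant and $G$ is unimodular, the second sum is $\vol P$ times the first. Now $\bar w^{-1}$ is the product of the $b$ graded components of $x_0$, so it is uniformly distributed, and the claim follows.

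To compute $J$ we use a Harder--Narasimhan recursion, as in \cite{re}. Suppose $\Gamma$ is the concatenation of polygons $\Gamma_1,\Gamma_2$ with endpoints $(n_1,m_1)$ and $(n_2,m_2)$, and that every slope of $\Gamma_1$ is less than every slope of $\Gamma_2$. We claim that
\begin{equation}\label{hn}
J(\Gamma)=L^{n_1m_2}J(\Gamma_1)J(\Gamma_2).
\end{equation}
Only $x\in\Mat_n(\cO)$ contribute, and on the domain of integration $dx$ is $L^{nm}/(q)_n$ times additive measure. Each $x$ has a unique invariant subspace with polygon $\Gamma_2$. In a basis of $\cO^n$ adapted to this subspace, $x$ is block triangular with diagonal blocks $x_2,x_1$. We change variables to the subspace and the three blocks.
\begin{itemize}
\item The Grassmannian has volume $(q)_n/((q)_{n_1}(q)_{n_2})$.
\item The Jacobian is the absolute value of the determinant of $\xi\mapsto\xi x_2-x_1\xi$, namely $q^{n_2m_1}$.
\item As the off-diagonal block varies, $\coker x$ is a uniformly random extension of $\coker x_1$ by $\coker x_2$. So the mean of $f(\coker x)$ is $f(\coker x_1)f(\coker x_2)$.
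\end{itemize}
Since $nm-n_1m_1-n_2m_2-n_2m_1=n_1m_2$, we get \eqref{hn}.

By Lemma~\ref{hall}, summing over all polygons ending at $(n,m)$ gives
\[
\sum_\Gamma J(\Gamma)=\sum_{k_1+\dots+k_n=m}\ \prod_{i=1}^nL^{(i-1)k_i}A_{k_i}.
\]
Let $J'(\Gamma)$ be the sum of those terms on the right for which the points $(j,k_1+\dots+k_j)$, $0\le j\le n$, have lower convex hull $\Gamma$. Cutting at a vertex shows that $J'$ also satisfies \eqref{hn}. Only one polygon ending at $(n,m)$ is a segment, so $J=J'$ by induction on $n$.

The terms of $J'(\Gamma_d)$ correspond to the excursions of length $bd$, via $v_j=b(k_1+\dots+k_j)-aj$. Summation by parts gives
\[
\sum_i(i-1)k_i=\frac{abd^2-ad}2-\frac1b\sum_jv_j.
\]
So $J(\Gamma_d)=L^{(abd^2-ad)/2}W_d$. By Proposition~\ref{unip} this is the value of $c$ at a unipotent Jordan block. Multiplying by $q^{ab\,d(d-1)/2}$ gives the result.
\end{proof}

\subsection{From paths to core multipartitions}\label{detsec}

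The next lemma expresses the excursion series through an $a\times a$ determinant whose entries are linear in the $D_k$. A quotient of determinants also plays a part in \cite{hlo}. What matters here is that $f$ is arbitrary, so that the formula can be iterated.

\begin{lemma}\label{det}
Let $\Delta(t)=\sum_{n\ge0}\Delta_nt^n$, where
\[
\Delta_n=\sum_{\substack{k_0,\dots,k_{a-1}\ge0\\k_0+\dots+k_{a-1}=an}}\ep\bigl((i+bk_i)_i\bigr)\prod_{i=0}^{a-1}q^{(bk_i^2+2ik_i-ak_i)/2a}\,L^{k_i}D_{k_i}.
\]
Then $\sum_dW_dt^d=\Delta(qt)/\Delta(t)$.
\end{lemma}

\begin{proof}
We work with formal power series in $s$, where $t=s^b$. For $-a\le j<0$, define functions on the integers $v\ge-a$ by
\[
\phi_j(v)=\begin{cases}\delta_{vj}&(v<0)\\sq^{v/b}\phi_j(v-a)&(v\ge0),\end{cases}
\qquad\psi_j(v)=\sum_{k\ge0}L^kD_k\,\phi_j(v+bk).
\]
The order of $\phi_j(v)$ in $s$ tends to infinity with $v$, so all the sums below converge. Since $A_f(t)D_f(Lt)=D_f(t)$, for $v\ge0$ we have
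\begin{equation}\label{rec}
sq^{v/b}\sum_kA_k\psi_j(v-a+bk)=sq^{v/b}\sum_kD_k\phi_j(v-a+bk)=\psi_j(v).
\end{equation}

We first check that $\det(\psi_j(v))_{-a\le v,j<0}=\Delta(t)$. Take row $v=i-a$ and the term indexed by $k$, and write $i+bk=r+am$ with $0\le r<a$. This term contributes only to column $j=r-a$, and
\[
\phi_j(v+bk)=s^mq^{(\varphi(i+bk)-\varphi(r))/b},\qquad\text{where }\varphi(u)=u(u-a)/2a.
\]
In a non-zero term of the determinant, the remainders $r$ form a permutation of $0,\dots,a-1$. So $\sum_ik_i=an$ for some $n$, the power of $s$ is $bn$, and the term is the one appearing in $\Delta_n$.

Now let $\Psi(v)$ be the determinant of the matrix $(\psi_j(u))$ with rows $u=1-a,\dots,-1,v$. Then $\Psi$ vanishes on $\{1-a,\dots,-1\}$, and $\Psi(-a)=(-1)^{a-1}\Delta(t)$.

Let $\phi_j^+(v)$ denote $\phi_j(v-1)$ with $s$ replaced by $q^{1/b}s$. On $v\ge1-a$ we have $\phi_{j+1}=\phi_j^+$ for $j<-1$, and $\phi_{-a}=s\phi_{-1}^+$. The same relations hold for the $\psi_j$. Hence $\Psi(0)=(-1)^{a-1}s\Delta(qt)$.

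Being a linear combination of the $\psi_j$, the function $\Psi$ satisfies
\[
\Psi(v)=sq^{v/b}\sum_kA_k\Psi(v-a+bk)\qquad(v\ge0)
\]
by \eqref{rec}. The only non-zero term here with a negative argument is $s\Psi(-a)$, which occurs for $v=k=0$. Iterating from $v=0$ therefore gives $\Psi(0)=s\Psi(-a)\sum_dW_dt^d$, as required.
\end{proof}

Given a positive integer $\kappa$ and a sequence $\sigma$, say that $f$ has \emph{shape} $(\kappa,\sigma)$ if
\[
D_f(t)=\sum_{n\ge0}(-\rho t)^nq^{\kappa n^2/2}\sigma_n
\]
for some real $\rho>0$. For a function defined over an extension of $\F$, we use the value of $q$ belonging to that extension.

\begin{propn}\label{shape}
Suppose $f$ has shape $(\kappa,\sigma)$. Let $\kappa'=a\kappa+b$ and $e=[\F(\omega):\F]$. Then $f'_\omega$ has shape
\[
\bigl(\kappa',\ \mathsf N_e(q^{\kappa'})\,\mathsf C_{a,\kappa'}(q)\,\sigma\bigr).
\]
\end{propn}

\begin{proof}
By Lemma~\ref{hall}, Proposition~\ref{paths} and Lemma~\ref{det}, we have $D_{f'_1}(t)=\Delta(qL^{a(b-1)/2}t)$. Substitute $D_k=(-\rho)^kq^{\kappa k^2/2}\sigma_k$ and $k_i=n+l_i$ in $\Delta_n$, so that $\sum_il_i=0$. Apart from a constant multiple of $n$, the exponent of $q$ becomes
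\[
\frac{\kappa'n^2}2+\frac1{2a}\sum_i(\kappa'l_i^2+2il_i).
\]
Since $\kappa'\equiv b\pmod a$, the sign is $(-1)^{an+(a-1)bn}\ep((i+\kappa'l_i)_i)$. Here $a+(a-1)b$ is odd, because $a$ and $b$ are not both even. By Lemma~\ref{rewrite}, $f'_1$ has shape $(\kappa',\mathsf C_{a,\kappa'}(q)\sigma)$.

Now take the coefficient of $t^{en}$ in Proposition~\ref{mult}, choosing the term of degree $n+l_j$ from the $j$th factor. The exponent of $q$ is $e\kappa'n^2/2+\kappa'\sum_jl_j^2/2$. The root of unity is
\[
(-1)^{en}\zeta^{ne(e-1)/2}\zeta^{\sum_jjl_j}=(-1)^n\zeta^{\sum_jjl_j}.
\]
This is the stated shape.
\end{proof}

\subsection{Proof of the product formula}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $R_j$ be the branches, and $I$ the sum of their pairwise intersection numbers. Then $\delta=I+\sum_j\delta(R_j)$. Applying the multiplicative function $1$ to Lemma~\ref{union} gives $s_n(R)=L^{In^2}\prod_js_n(R_j)$. The claim now follows from Lemma~\ref{zeta}(2) and Theorem~\ref{entire}.

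(2) and (3). Let $f^{(0)}=1$, which has shape $(1,(1/(q)_n)_n)$. Let $f^{(i)}=(f^{(i-1)})'_\omega$, formed over $\F_{i-1}$ using $a_i,b_i$ and the residue $\omega$ from step $i$. By Propositions~\ref{mult} and~\ref{shape}, each $f^{(i)}$ is multiplicative, and $f^{(g)}$ has shape $(\kappa_g,\sigma)$, where $\sigma$ is the sequence described in (2). By Lemma~\ref{limits}, $\sigma_n$ tends to the product in (3), which is non-zero.

Write $\nu_i$ for $\nu$ formed using $(\F_i,x_i,y_i)$. At step $i$, the ring $R_x$ is a complete local ring with residue field $\F_i$. It contains $\F_i$ by Hensel's Lemma, and so equals $\F_i\ps{x_i,y_i}$. Applying \eqref{descent} to $K^n$, for which $d=e_iN_in$, gives
\[
f^{(i-1)}(\nu_{i-1}(K^n))=q_{i-1}^{-a_ib_id(d-1)/2}f^{(i)}(\nu_i(K^n)).
\]
At the start we have $f^{(0)}(\nu_0(K^n))=s_n(R)$. At the end $\F_g\ps{x_g}=S$, so $\nu_g(K^n)=[\F_g^n]$ and $\Pi_n(1)=(q_g)_n$. Lemma~\ref{zeta}(2) and the definition of $D_{f^{(g)}}$ now show that
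\[
Z_{R,n}(1)=q^{\gamma_2n^2+\gamma_1n}\sigma_n
\]
for real numbers $\gamma_1,\gamma_2$ independent of $n$. By Theorem~\ref{entire} the left-hand side tends to $Z_R(1)$, which is finite and at least $1$. Since $\sigma_n$ also has a finite non-zero limit, we must have $\gamma_1=\gamma_2=0$. This proves (2), and letting $n\to\infty$ proves (3).
\end{proof}

\end{document}
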